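\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amsthm,amssymb}

\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\dv}{div}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\diff}{\mathrm d}
\newcommand{\del}{\partial}
\newcommand{\delb}{\bar\partial}
\newcommand{\cG}{\mathcal G}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Negative definite connections with arbitrary fundamental group}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
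Fine and Panov showed that a negative definite $\SO(3)$-connection over a four-manifold makes the associated two-sphere bundle a symplectic Calabi--Yau manifold. Their compact examples all have negatively curved base. They asked whether the base can be simply connected and, if not, how its fundamental group is restricted.

We prove that there is no restriction: every finitely presented group is the fundamental group of infinitely many closed four-manifolds with negative definite connections. In particular we obtain simply connected symplectic Calabi--Yau six-manifolds having both $b_3=0$ and $c_2\cdot[\omega]<0$.

The proof has two parts. The first is a criterion for the resolution of a hyperbolic cone-manifold to carry a negative definite connection. The second is an explicit family of cone-manifolds, tiled by bitruncated simplices, which meet the criterion.
\end{abstract}

\tableofcontents

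\section{Introduction}

\subsection{Definite connections and the fundamental group}

This article concerns the topology of the four-manifolds which carry the following structure, a case of Weinstein's fat connections \cite{weinstein}.

\begin{definition}
An $\SO(3)$-connection over a four-manifold $X$ is \emph{definite} if, at each point, the three components of its curvature span a three-dimensional subspace of $\Lambda^2$ on which the wedge product is definite.
\end{definition}

A definite connection orients $X$ and gives the associated two-sphere bundle $Z\to X$ a symplectic form $\omega$. Fine and Panov \cite[\S2]{FP09} attached a sign to such a connection. They proved that when the sign is negative,
\begin{equation}\label{chern}
c_1(Z)=0,\qquad c_2(Z)\cdot[\omega]=-2\bigl(\chi(X)+3\tau(X)\bigr),
\end{equation}
where $\chi$ is the Euler characteristic and $\tau$ the signature. The basic negative example, due to Reznikov \cite{reznikov}, is the Levi--Civita connection on the bundle $\Lambda^+$ of a hyperbolic manifold. In \cite{FP09}, hyperbolic manifolds give symplectic Calabi--Yau manifolds with $c_2\cdot[\omega]<0$, and fake projective planes give others with $b_1=b_3=0$. This settled two questions of Smith--Thomas--Yau \cite{STY}.

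The main problem about negative definite connections left open in \cite[\S6]{FP09} is whether one exists over a closed simply connected manifold. Failing that, the authors ask which fundamental groups occur, and whether the base can have any higher homotopy. We answer all three questions.

\begin{theorem}\label{main}
Let $\Gamma$ be a finitely presented group. There are closed connected four-manifolds $X$, of arbitrarily large Euler characteristic, which have $\pi_1(X)\cong\Gamma$ and admit a negative definite connection. They can be chosen with $\pi_2(X)\neq0$ and $\chi(X)+3\tau(X)>0$.
\end{theorem}

The sphere bundle has $\pi_1(Z)=\pi_1(X)$ and $b_3(Z)=b_1(X)+b_3(X)$, so (\ref{chern}) gives the following.

\begin{corollary}\label{CY}
Every finitely presented group $\Gamma$ is the fundamental group of infinitely many closed symplectic six-manifolds with $c_1=0$, $b_3=2b_1(\Gamma)$ and $c_2\cdot[\omega]<0$, each of which is smoothly fibred by symplectic two-spheres.
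\end{corollary}

\subsection{Earlier constructions}

To our knowledge, the closed manifolds previously known to carry negative definite connections all have metrics of negative sectional curvature, and so are aspherical. They are the real and complex-hyperbolic manifolds, the branched covers of Gromov--Thurston \cite{GT}, and sufficiently pinched manifolds such as those of Ontaneda \cite{ontaneda}; see \cite[\S3]{FP09}.

For six-manifolds more was known. Fine and Panov found simply connected symplectic Calabi--Yau manifolds with $b_3=0$ \cite{FP10,FP13}, and in \cite{FP13} they realised every finitely presented fundamental group, using the hyperbolic orbifolds of Panov--Petrunin \cite{PP}. Their method resolves the twistor space of an orbifold. It does not produce a smooth four-dimensional base with a definite connection. Corollary \ref{CY} adds to that realisation theorem the fibration, the value of $b_3$ and the sign of $c_2\cdot[\omega]$.

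\subsection{Outline of the proof}

We resolve singularities in dimension four. In \S\ref{local} we build definite connections over complex surfaces from a volume form and a vector field. In \S\ref{resolving} we graft these onto a hyperbolic cone-manifold along its singular surfaces. The idea that cone angles greater than $2\pi$ can be smoothed with a favourable sign is that of Gromov--Thurston. Here the excess angle is also used to resolve cyclic quotient singularities lying on the surfaces. Such points can have links of small diameter, and this is what allows us to leave the class of aspherical manifolds. The exceptional spheres must have self-intersection at most $-3$, as in the non-compact examples of \cite[\S6]{FP09} and Calderbank--Singer \cite{CS}.

In \S\ref{examples} we construct suitable cone-manifolds from edge-coloured graphs. They are abelian branched covers, in the spirit of Hirzebruch's covers of line arrangements \cite{hirzebruch}. Their topology is computed in \S\ref{topology}.

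\section{Definite connections from volume forms}\label{local}

\subsection{A criterion for definiteness}

Let $\epsilon_1,\epsilon_2,\epsilon_3$ be a basis of $\mathfrak{so}(3)$ with $[\epsilon_1,\epsilon_2]=\epsilon_3$ and cyclic permutations. We write a connection locally as $\diff+\alpha\epsilon_1+(\re a)\epsilon_2+(\im a)\epsilon_3$, with $\alpha$ a real and $a$ a complex 1-form. The components of its curvature are $F,\re G,\im G$, where
\begin{equation}\label{curv}
F=\diff\alpha+\tfrac i2a\wedge\bar a,\qquad G=\diff a+i\alpha\wedge a.
\end{equation}

\begin{lemma}\label{criterion}
There is a constant $\varepsilon_0\in(0,1)$ such that a connection is definite at any point where one of the following holds.
\begin{enumerate}
\item $G$ is a non-zero $(2,0)$-form for a linear complex structure tamed by $F$.
\item For some basis $\sigma_1,\sigma_2$ of the $(1,0)$-forms of a linear complex structure, $F=i\sum H_{jk}\sigma_j\wedge\bar\sigma_k$ is positive with $|H_{12}|\leq\frac12\sqrt{H_{11}H_{22}}$, and $G$ is a non-zero multiple of $(\sigma_1+\nu\bar\sigma_1)\wedge\sigma_2$ with $|\nu|\leq\varepsilon_0$.
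\end{enumerate}
\end{lemma}

\begin{proof}
In the first case the span of the curvature is that of $F^{1,1},\re G,\im G$. These forms are orthogonal for the wedge product and have positive squares.

In the second case, rescale the $\sigma_j$ by positive numbers so that $H_{11}=H_{22}=1$. Then $F$ lies in a fixed compact set of positive $(1,1)$-forms. For small $|\nu|$, all of these tame the complex structure with $(1,0)$-forms $\sigma_1+\nu\bar\sigma_1$ and $\sigma_2$, so the first case applies.
\end{proof}

\subsection{Volume forms and vector fields}

Let $\mu$ be a volume form on a complex surface and $v$ a smooth vector field of type $(1,0)$. In holomorphic coordinates write $\mu$ as $e^h$ times the Euclidean volume form, and put
\[
\Omega=e^{h/2}\diff z_1\wedge\diff z_2,\qquad \alpha=\im\del h,\qquad a=\iota_v\Omega .
\]
A holomorphic change of coordinates replaces $(\Omega,\alpha,a)$ by $(e^{i\theta}\Omega,\alpha-\diff\theta,e^{i\theta}a)$ for a real function $\theta$. So $(\alpha,a)$ defines an $\SO(3)$-connection $\nabla(\mu,v)$ on $\R\oplus K^{-1}$, where $K$ is the canonical bundle. We identify the bundles arising from different $\mu$ by positive rescaling.

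Conjugating the coordinates and $v$ replaces $(\alpha,a)$ by $(-\alpha,\bar a)$, which is again a gauge transformation. Hence $\nabla(\mu,v)$ makes sense even if the complex structure is defined only up to sign, provided $\re v$ is globally defined.

Write $\omega_\mu=i\del\delb h$ and $\dv_\mu v=v(h)+\sum\del v^j/\del z_j$. Since $2i\alpha=\del h-\delb h$, equation (\ref{curv}) gives
\begin{equation}\label{modelcurv}
F=\omega_\mu+\tfrac i2a\wedge\bar a,\qquad
G=(\dv_\mu v)\,\Omega+e^{h/2}\,\delb\bigl(\iota_v(\diff z_1\wedge\diff z_2)\bigr).
\end{equation}
The form $a$ has type $(1,0)$, so $F\geq\omega_\mu$. The first part of Lemma \ref{criterion} now yields:

\begin{lemma}\label{holomorphic}
The connection $\nabla(\mu,v)$ is definite on any open set where $\omega_\mu>0$, $v$ is holomorphic and $\dv_\mu v\neq0$.
\end{lemma}

\subsection{Hyperbolic space}

Give the unit ball in $\C^2$ the hyperbolic metric $g=4|\diff z|^2/(1-|z|^2)^2$, and set
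\begin{equation}\label{hyp}
\alpha=\frac{2\im(\bar z_1\diff z_1+\bar z_2\diff z_2)}{1-|z|^2},\qquad
a=\frac{2(z_1\diff z_2-z_2\diff z_1)}{1-|z|^2}.
\end{equation}
Substitution in (\ref{curv}) gives
\begin{equation}\label{hypcurv}
F=\frac{2i\sum\diff z_j\wedge\diff\bar z_j}{(1-|z|^2)^2},\qquad
G=\frac{4\,\diff z_1\wedge\diff z_2}{(1-|z|^2)^2}.
\end{equation}
Thus $F,\re G,\im G$ is the standard frame of $\Lambda^+$. Read in this frame, (\ref{hyp}) is a metric connection on $\Lambda^+$ which is torsion free by the Bianchi identity. It is therefore the Levi--Civita connection $\nabla^g$, which is negative definite \cite[\S3.2]{FP09}.

\section{Resolving hyperbolic cone-manifolds}\label{resolving}

\subsection{Cone-manifolds and their resolutions}

Write $\zeta_j=\log z_j=\rho_j+i\theta_j$ for coordinates on the universal cover of the hyperbolic ball minus its two complex coordinate axes. Let $L\subset\R^2$ be a lattice containing non-zero vectors on both axes. Divide the cover by the translations $2\pi iL$, and let $U_L$ be the metric completion, oriented by the $\zeta_j$.

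The completion adds two \emph{branches}, $\{z_1=0\}$ and $\{z_2=0\}$, which meet at a single \emph{node}. If $(0,\beta)$, with $\beta>0$, is primitive in $L$, the cone angle along $\{z_2=0\}$ is $2\pi\beta$. The node is a manifold point if $L$ is \emph{rectangular}, that is, generated by vectors on the axes. Otherwise it is a cyclic quotient singularity.

\begin{definition}
By a \emph{cone-manifold} we mean a compact connected oriented space $Y$ locally modelled on open subsets of the spaces $U_L$. We write $D\subset Y$ for the union of the branches, and require it to be a union of embedded closed orientable surfaces.
\end{definition}

When all the lattices are rectangular, these are cone-manifolds of the kind studied by Martelli--Riolo \cite{MR}.

\subsubsection{A complex neighbourhood of the singular set}

The surfaces in $D$ are totally geodesic and have flat normal bundle. In Fermi coordinates, a tube around one of them is therefore locally a product of two hyperbolic cone-surfaces, and the transition maps are products of isometries. Give each tube the \emph{product} metric. Near a node, both tubes are then described by the analogue of $U_L$ in which the ball is replaced by the bidisc $H^2\times H^2$. Plumbing the tubes accordingly gives a space $N\supset D$.

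Away from $D$, the space $N$ has a complex structure up to sign. We treat this ambiguity by passing to the double cover on which a sign is chosen, and making all choices invariant under the deck involution. We will not mention it again.

Let $\mu_0$ be the volume form of the product metric. Then $\omega_0:=\omega_{\mu_0}$ is the product K\"ahler form, and
\begin{equation}\label{div0}
\dv_{\mu_0}\frac{\del}{\del\zeta_j}=\frac{1+|z_j|^2}{1-|z_j|^2}\geq1.
\end{equation}

Call an object near $D$ \emph{conically smooth} if, near each point of $D$, it is smooth in the variables $z_1,z_2$ and invariant under rotation about the branches through that point. After shrinking $N$, we identify it with a neighbourhood of $D$ in $Y$ as follows. Near the nodes use the identity in the coordinates $z_j$. Elsewhere use the normal exponential map. Along a branch $\{z_2=0\}$, interpolate between the two with a cut-off function of $|z_1|$.

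This identification is conically smooth and commutes with the reflections $\theta_j\mapsto-\theta_j$ in the normal angles. It is the identity on $D$, and its derivative multiplies normal vectors by positive numbers. In particular, at points of $D$ the hyperbolic metric is Hermitian and is diagonal for the local product structure of $N$.

\subsubsection{The resolution}

At a node, let $\gamma_0,\dots,\gamma_{r+1}$ be the lattice points on the compact edges of the convex hull of $(L\setminus0)\cap\R^2_{\geq0}$, listed from the second axis to the first. These are the rays of the minimal toric resolution \cite[\S2.6]{fulton}. It has holomorphic charts $(x,y)$ given by
\begin{equation}\label{toric}
(\zeta_1,\zeta_2)=\gamma_j\log y+\gamma_{j+1}\log x,
\end{equation}
in which $\gamma_j$ corresponds to the curve $\{y=0\}$. For $1\leq j\leq r$ this curve is a sphere of self-intersection $-e_j$, where $\gamma_{j-1}+\gamma_{j+1}=e_j\gamma_j$. Near any other point of a branch $\{z_2=0\}$ of angle $2\pi\beta$, we use $y=e^{\zeta_2/\beta}$ as normal coordinate.

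These charts define a closed smooth oriented four-manifold $X\to Y$, the \emph{resolution} of $Y$. Since cones are replaced by simply connected plumbings, $\pi_1(X)=\pi_1(Y)$. The preimage $C$ of $D$ is a normal crossing curve in the complex surface lying over $N$.

Define the \emph{weight} of a component of $C$ to be the sum of the two coordinates of its ray. For the proper transform of a surface of cone angle $2\pi\beta$, the weight is $\beta$. We can now state the main result of this section.

\begin{theorem}\label{resolution}
Let $X$ be the resolution of a cone-manifold. Suppose that every component $\Sigma$ of $C$ has weight greater than $1$ and satisfies
\begin{equation}\label{adjunction}
\chi(\Sigma)+\Sigma\cdot\Sigma<0 .
\end{equation}
Then $X$ admits a negative definite connection inducing the given orientation.
\end{theorem}

Inequality (\ref{adjunction}) is the adjunction inequality of \cite[\S4.4]{FP09}; here it says that $K\cdot\Sigma>0$. The next lemma makes it easy to check.

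\begin{lemma}\label{selfint}
The self-intersection of the proper transform of a surface in $D$ is a sum of contributions from its nodes. If the surface is $\{z_2=0\}$ at a node, with $\gamma_0=(0,\beta)$ and $\gamma_1=(b,c)$, that node contributes $-c/\beta$.
\end{lemma}

\begin{proof}
Away from the nodes, $|z_2|^{1/\beta}$ is a flat norm on the normal bundle. At a node, (\ref{toric}) shows that the frame $\del/\del y$ has norm $|x|^{c/\beta}$. The logarithm of the norm of a meromorphic section is thus harmonic apart from logarithmic singularities. Their coefficients sum to zero, which gives $\Sigma\cdot\Sigma+\sum c/\beta=0$.
\end{proof}

For the rest of \S\ref{resolving} we assume the hypotheses of Theorem \ref{resolution}.

\subsection{A smooth volume form and a vector field}

The fields $\del/\del\zeta_j$ extend holomorphically over the resolution of a node, and are tangent to $C$.

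\begin{lemma}\label{mu1}
There are a smooth volume form $\mu_1$ near $C$, with $\omega_1:=\omega_{\mu_1}>0$, and a number $r_0>0$ such that the following hold at each node.
\begin{enumerate}
\item $\re\dv_{\mu_1}(\del/\del\zeta_j)>0$, for $j=1,2$, on $C\cap\{|z_1|,|z_2|\leq r_0\}$.
\item At those points of this set which lie on a proper transform, $\omega_1$ is diagonal in the corresponding chart (\ref{toric}).
\end{enumerate}
\end{lemma}

\begin{proof}
A volume form $\mu$ is the same as a Hermitian metric on $K$, and $\omega_\mu$ is its curvature form. By (\ref{adjunction}), $K|_C$ is ample, so it has a metric with positive curvature on every component. On each exceptional sphere, average the logarithm of this metric over the two-torus of rotations. This preserves positivity and does not change the metric at the double points of $C$.

Extend the metric to a neighbourhood of $C$, using $h(x,y)=h(x,0)+h(0,y)-h(0,0)$ near each double point. The curvature is now positive and diagonal near the double points, and positive on the tangent lines to $C$. Add $M|\sigma|^2$ to $h$, where $\sigma$ is the defining section of $\mathcal O(C)$, measured in any Hermitian metric. At points of $C$ this adds a semi-positive form to the curvature. The added form vanishes on tangent lines to $C$, and is positive on normal directions away from the double points. For large $M$ we obtain $\omega_1>0$ near $C$, and part 2 holds for small $r_0$.

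At the origin of the chart (\ref{toric}), both $x\,\del/\del x$ and $y\,\del/\del y$ have divergence $1$. So the two divergences in part 1 are there the coefficients of the linear function equal to $1$ on $\gamma_j$ and $\gamma_{j+1}$. These are positive, because the edge joining $\gamma_j$ to $\gamma_{j+1}$ has negative slope. On an exceptional sphere, $h$ is a convex function of $\log|x|$. Each divergence is therefore real and monotone along the sphere, and so is positive on all of it. Part 1 follows for small $r_0$.
\end{proof}

Let $\lambda\colon\R\to[0,1]$ be a smooth function equal to $1$ near $-\infty$ and to $0$ on $[\log r_0,\infty)$. Near a node, put
\[
v=\frac12\sum_{j}\lambda(\rho_j)\frac{\del}{\del\zeta_j},\qquad
\kappa(\mu)=\sum_j\lambda(\rho_j)\dv_\mu\frac{\del}{\del\zeta_j}.
\]
Along the rest of a branch $\{z_2=0\}$, extend these by $v=\frac12\del/\del\zeta_2$ and $\kappa(\mu)=2\dv_\mu v$. Then $v$ is smooth near $C\subset X$, and also conically smooth near $D\subset Y$.

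Close to $C$, at least one of the $\lambda(\rho_j)$ equals $1$. Moreover $\dv_{\mu_1}(\del/\del\zeta_2)=1/\beta$ on a branch $\{z_2=0\}$ of weight $\beta$. So by (\ref{div0}) and Lemma \ref{mu1} there is $\kappa_0>0$, independent of $\lambda$, such that
\begin{equation}\label{kappa}
\kappa(\mu_0)\geq\kappa_0,\qquad\re\kappa(\mu_1)\geq\kappa_0\qquad\text{near }C.
\end{equation}
We now fix $\lambda$ with $|\lambda'|\leq\varepsilon_0\kappa_0$.

The field $v$ is holomorphic outside finitely many \emph{transition regions}. Up to exchanging the indices, each is a thin neighbourhood of a compact annulus $\{z_2=0,\ r_1\leq|z_1|\leq r_0\}$. There, in the coordinates $\zeta_j$, equation (\ref{modelcurv}) reads
\begin{equation}\label{transition}
a=\tfrac12e^{h/2}(\lambda\,\diff\zeta_2-\diff\zeta_1),\qquad
G=\tfrac12e^{h/2}\bigl(\kappa(\mu)\,\diff\zeta_1+\lambda'\,\diff\rho_1\bigr)\wedge\diff\zeta_2 .
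\end{equation}
Whenever $\re\kappa(\mu)\geq\kappa_0$, this $G$ has the form required in Lemma \ref{criterion}(2), with $\sigma_j=\diff\zeta_j$ and $\nu=\lambda'/(2\kappa(\mu)+\lambda')$.

\subsection{Matching with the hyperbolic connection}

\begin{lemma}\label{matching}
There is a definite connection over $Y\setminus D$ which equals $\nabla^g$ outside a small neighbourhood of $D$, and equals $\nabla^0:=\nabla(\mu_0,v)$ on a smaller neighbourhood.
\end{lemma}

\begin{proof}
Everything in this proof is conically smooth, so it can be evaluated on $D$.

We first identify the two bundles so that $b=\nabla^0-\nabla^g$ vanishes at every point of $D$. Along $D$, both bundles are $\R\oplus K^{-1}$. Near a node both are trivialised by the coordinates $z_j$, compatibly with this. Extend these identifications, equivariantly under the local rotations, to a neighbourhood of $D$.

Near a node, $\nabla^0$ is given by
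\[
\alpha=\sum_j\frac{2\im(\bar z_j\diff z_j)}{1-|z_j|^2},\qquad
a=\frac{2(z_1\diff z_2-z_2\diff z_1)}{(1-|z_1|^2)(1-|z_2|^2)}.
\]
This agrees with (\ref{hyp}) where $z_1z_2=0$, so $b$ vanishes on $D$ near the nodes.

Elsewhere, the two connections have the same pull-back to $D$. Indeed both pull-backs preserve the splitting $\R\oplus K^{-1}$: for $\nabla^g$ because $D$ is totally geodesic, and for $\nabla^0$ because $v$ is tangent to $D$. On $K^{-1}$, both are the tensor product of the Levi--Civita connection of $D$ and the flat normal connection. So only the normal component of $b$ remains. Let $\xi$ be the section of the adjoint bundle which is linear on each normal disc and has this normal component as its derivative. It vanishes near the nodes. Changing the identification by $\exp(\pm\xi)$, with the appropriate sign, makes $b$ vanish on $D$. It does not change the identification along $D$ itself.

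Next we check that at points of $D$ every convex combination of the two curvatures is definite. By (\ref{hypcurv}) and (\ref{modelcurv}), both forms $F$ are positive and diagonal there; for $\nabla^0$ this uses that $a$ is conormal to $D$. Outside the transition regions both forms $G$ are positive multiples of $\Omega$, and Lemma \ref{criterion}(1) applies. In a transition region, adding a positive multiple of $\Omega$ to $G$ in (\ref{transition}) only increases $\kappa$. So Lemma \ref{criterion}(2) applies, with $\sigma_2=\diff z_2$. By compactness, the convex combinations are uniformly definite near $D$.

Finally we interpolate. Patch together the functions $|z_1z_2|/|z|$ near the nodes and $|z_2|$ along the branches. This gives a rotation-invariant function $r$, smooth off $D$, which is comparable to the distance from $D$ and has bounded derivative. Thus $|b|=O(r)$. For small $\delta>0$ choose a function $u$ of $r$, with values in $[0,1]$, such that
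\[
u=1\text{ for }r\leq\delta^2,\qquad u=0\text{ for }r\geq\delta,\qquad|\diff u|=O\bigl(1/(r|\log\delta|)\bigr).
\]
The curvature of $\nabla^g+ub$ differs from the convex combination with coefficients $1-u$ and $u$ by
\[
\diff u\wedge b-\tfrac12u(1-u)[b\wedge b]=O\bigl(|\log\delta|^{-1}+\delta^2\bigr).
\]
So $\nabla^g+ub$ is definite when $\delta$ is small.
\end{proof}

\subsection{Extending over the resolution}

It remains to replace $\mu_0$ by a volume form which is smooth on $X$. We do this by truncating a potential with logarithmic poles, a standard device in K\"ahler geometry. The truncation has to be slow in order to control the transition regions.

\begin{proof}[Proof of Theorem \ref{resolution}]
Let $\psi=\log(\mu_0/\mu_1)$. Consider a chart (\ref{toric}) in which $\{y=0\}$ and $\{x=0\}$ have weights $\beta$ and $\beta'$. The densities of $\mu_0$ and $\mu_1$ in the coordinates $\zeta_j$ are comparable to $|z_1z_2|^2=|y|^{2\beta}|x|^{2\beta'}$ and to $|xy|^2$ respectively. The same holds, without the factors in $x$, along the rest of $C$. All weights exceed $1$, so $\psi\to-\infty$ along $C$.

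Given $t_0,\delta>0$, choose a smooth convex function $f$ which is constant near $-\infty$, equals $t$ for $t\geq-t_0$, and has $f''\leq\delta$. Put
\[
\mu=e^{f(\psi)}\mu_1,\qquad s=f'(\psi)\in[0,1].
\]
Then $\mu$ extends smoothly over $C$, and $\mu=\mu_0$ where $\psi\geq-t_0$. Moreover
\begin{equation}\label{mixed}
\omega_\mu=s\omega_0+(1-s)\omega_1+f''(\psi)\,i\del\psi\wedge\delb\psi,\qquad
\kappa(\mu)=s\kappa(\mu_0)+(1-s)\kappa(\mu_1).
\end{equation}

We claim that, for small $\delta$, the connection $\nabla(\mu,v)$ is definite on a neighbourhood $U$ of $C$ which does not depend on $t_0$. By (\ref{kappa}) and (\ref{mixed}), $\omega_\mu>0$ and $\re\kappa(\mu)\geq\kappa_0$ on a fixed neighbourhood of $C$. Outside the transition regions the claim follows from Lemma \ref{holomorphic}.

In a transition region we must verify the condition on $F$ in Lemma \ref{criterion}(2). Write the matrix of $F$ in the basis $\diff\zeta_j$ as $H=H'+H''$, where $H'$ is the matrix of $s\omega_0+(1-s)\omega_1$. The form $\omega_0$ is diagonal. As we approach $C$, the lines spanned by $\del/\del\zeta_1$ and $\del/\del\zeta_2$ tend to the coordinate directions of (\ref{toric}), which are $\omega_1$-orthogonal by Lemma \ref{mu1}. Also, $\del/\del\zeta_1$ does not vanish on the annulus in $C$. So for small $U$ there is $c>0$ such that, for all $s\in[0,1]$,
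\[
H'_{11}\geq c,\qquad|H'_{12}|\leq\tfrac14\sqrt{H'_{11}H'_{22}}.
\]
(The second inequality passes from $s=0,1$ to all $s$ by Cauchy--Schwarz.)

The matrix $H''$ is semi-positive, and by (\ref{transition}) and (\ref{mixed}),
\[
H''_{11}=f''(\psi)\,|\del\psi/\del\zeta_1|^2+\tfrac18e^h.
\]
Here $\del\psi/\del\zeta_1$ is the difference of the divergences of $\del/\del\zeta_1$ for $\mu_0$ and $\mu_1$, so it is bounded. Since $\mu\leq\max(\mu_0,\mu_1)$, the density $e^h$ of $\mu$ in the coordinates $\zeta_j$ tends to zero along $C$, uniformly in $f$. Hence $H''_{11}\leq c/16$ once $U$ and $\delta$ are small. Then
\[
|H_{12}|\leq\tfrac14\sqrt{H'_{11}H'_{22}}+\sqrt{H''_{11}H''_{22}}\leq\tfrac12\sqrt{H_{11}H_{22}},
\]
and the claim is proved.

Shrink $U$ so that the connection of Lemma \ref{matching} equals $\nabla(\mu_0,v)$ on $U\setminus C$. Then take $t_0$ so large that $\mu=\mu_0$ near the boundary of $U$. Replacing $\nabla(\mu_0,v)$ by $\nabla(\mu,v)$ on $U$ gives a smooth definite connection over $X$. It equals $\nabla^g$ on a non-empty open set. As $X$ is connected, it is negative definite and induces the given orientation.
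\end{proof}

\section{Cone-manifolds from coloured graphs}\label{examples}

From now on, indices lie in $\Z/5$, and $(i,j,k,l,m)$ denotes an ordering of all five of them.

\subsection{A bitruncated simplex}

The $5\times5$ matrix with diagonal entries $1$ and all other entries $-2/3$ has signature $(4,1)$. Let $\mathbf a_i\in\R^{4,1}$ have this Gram matrix, and put $\mathbf b_i=-\mathbf a_i+\frac25\sum_j\mathbf a_j$. The $\mathbf b_i$ are unit vectors, and for $i\neq j$,
\[
\langle\mathbf b_i,\mathbf b_j\rangle=-\tfrac23,\qquad\langle\mathbf a_i,\mathbf b_j\rangle=0,\qquad\langle\mathbf a_i,\mathbf b_i\rangle=-\tfrac53 .
\]

We use the following facts from \cite[\S\S2--4]{vinberg}. An indecomposable symmetric matrix of rank $5$ and signature $(4,1)$, with unit diagonal and non-positive entries elsewhere, is the Gram matrix of a polyhedron in $H^4$. The faces of the polyhedron correspond to the positive definite principal submatrices. It is compact if it has a vertex and every edge has two vertices.

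Our ten vectors thus define a polyhedron $P$ with facets $A_i,B_i$. A set of facets meets precisely when it contains at most two $A$'s, at most two $B$'s, and no repeated index. Each edge has two vertices, so $P$ is compact. It is a bitruncated simplex, a shape used for a different purpose in \cite{LMR}. Its two-faces are:
\begin{itemize}
\item twenty hexagons $A_i\cap B_j$, with dihedral angle $\pi/2$;
\item twenty triangles $A_i\cap A_j$ and $B_k\cap B_l$, with dihedral angle $\pi\beta_0$, where
\[
\beta_0=\pi^{-1}\arccos(2/3)>1/4 .
\]
\end{itemize}
Every edge lies in exactly one triangle.

Near the vertex $A_i\cap A_j\cap B_k\cap B_l$, the polytope is $\{0\leq\theta_1,\theta_2\leq\pi\beta_0\}$, where $\theta_1$ increases from $A_j$ to $A_i$ and $\theta_2$ increases from $B_l$ to $B_k$. Permutations of the indices act isometrically on $P$, with transpositions acting as reflections. We may therefore orient $P$ so that these coordinates are positively oriented exactly when $(i,j,k,l,m)$ is an even permutation of $(0,1,2,3,4)$.

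\subsection{A regular pentagon modulo $n$}

Fix an integer $q\geq3$ and let
\[
n=q^2+q-1,\qquad\varphi=q+1,\qquad R=(\Z/n)^2.
\]
Then $n$ is odd, and modulo $n$ we have $\varphi^2=\varphi+1$ and $\varphi^{-1}=q$. Consider the five points of $R$
\[
p_0=(0,0),\quad p_1=(1,0),\quad p_2=(\varphi,1),\quad p_3=(1,\varphi),\quad p_4=(0,1).
\]
Direct calculation gives two properties. First, any two sides of a triangle $p_kp_lp_m$ have determinant $\pm1$ or $\pm\varphi$, and so form a basis of $R$. Second, for all $m$,
\begin{equation}\label{pentagon}
p_{m+1}-p_{m-1}=\varphi\,(p_{m+2}-p_{m-2}).
\end{equation}

We say that the pairs $\{m+1,m-1\}$ and $\{m+2,m-2\}$ are \emph{matched}. Every pair of indices is matched with exactly one other. The ordering $(m+1,m-1,m+2,m-2,m)$ is even, and stays even when the two pairs are exchanged. Hence, if $\{i,j\}$ and $\{k,l\}$ are matched and $(i,j,k,l,m)$ is even,
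\begin{equation}\label{matched}
p_i-p_j=q'(p_k-p_l)\quad\text{with }q'\in\{q,q+1\}.
\end{equation}
The sign in (\ref{matched}) matters. The opposite sign would produce $(-2)$-spheres in the resolution, violating (\ref{adjunction}).

\subsection{The gluing}

By a \emph{coloured graph} we mean a finite connected bipartite graph $\cG$, possibly with multiple edges, in which each vertex meets one edge of each colour $i\in\Z/5$. A \emph{bicoloured cycle} is a component of the subgraph formed by the edges of two colours. Let $|\cG|$ be the two-complex obtained by attaching a disc to every bicoloured cycle.

\begin{definition}
A vertex of $\cG$ is \emph{special} if at least four of its edges lead to the same neighbour. The graph is \emph{admissible} if each bicoloured cycle has length $2$ or a multiple of $2n$, and every edge has a special endpoint.
\end{definition}

The next lemma uses the classical encoding of triangulations by coloured graphs \cite{FGG}.

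\begin{lemma}\label{graphs}
For every finitely presented group $\Gamma$ there is an admissible graph with $\pi_1|\cG|\cong\Gamma$.
\end{lemma}

\begin{proof}
Take a triangulated closed oriented four-manifold with fundamental group $\Gamma$, and pass to its barycentric subdivision. Let $\cG_0$ be the dual graph. Give an edge the colour $i\in\{0,\dots,4\}$ if the facet it crosses is opposite the barycentre of an $i$-simplex. The orientation makes $\cG_0$ bipartite. The complex $|\cG_0|$ is the dual two-skeleton, so it has fundamental group $\Gamma$.

Divide each edge, of colour $i$ say, into $n$ segments. Keep the colour $i$ on the odd-numbered segments. Replace each even-numbered segment by four parallel edges in the other four colours. The resulting graph $\cG$ is bipartite, because $n$ is odd, and all its new vertices are special. The old bicoloured cycles become $n$ times longer, and the new ones have length $2$. So $\cG$ is admissible. The new discs make each set of four parallel edges homotopic, so $\pi_1|\cG|\cong\pi_1|\cG_0|$.
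\end{proof}

Let $\cG$ be admissible, with vertex set $V$ and bipartition $\epsilon\colon V\to\{\pm1\}$. Write $uA_i$ for the neighbour of $u\in V$ along the edge of colour $i$. On the set of \emph{tiles} $T=V\times\{\pm1\}\times R$, define involutions, acting on the right, by
\begin{equation}\label{action}
(u,\eta,p)A_i=(uA_i,\ \eta,\ p-\epsilon(u)p_i),\qquad
(u,\eta,p)B_i=(u,\ -\eta,\ p+\eta p_i).
\end{equation}
Together they act transitively, and each $A_i$ commutes with each $B_j$.

Take one copy of $P$ for each tile $t$. Glue it by the identity to the copy $tA_i$ along the facet $A_i$, and to the copy $tB_i$ along the facet $B_i$. Call the result $Y$. We orient it by giving the copy $(u,\eta,p)$ the orientation of $P$ multiplied by $\epsilon(u)\eta$.

Exactly four tiles surround each hexagon, so $Y$ is hyperbolic away from the union $D$ of the triangles. Consider the vertex $A_i\cap A_j\cap B_k\cap B_l$ of a tile $t=(u,\eta,p)$. We may assume that $(i,j,k,l,m)$ is even and, moving to another tile at this vertex, that $\epsilon(u)=\eta=1$. A word fixing $t$ has even length in the $A$'s and in the $B$'s. The words $A_iA_j$ and $B_kB_l$ increase $\theta_1$ and $\theta_2$ respectively by $2\pi\beta_0$. So $Y$ is modelled at this vertex on $U_L$, where $L=\beta_0L_0$ and
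\[
L_0=\{(x,y)\in\Z^2:\ d\mid x,\quad x(p_i-p_j)=y(p_k-p_l)\}.
\]
Here $2d$ is the length of the $\{i,j\}$-coloured cycle through $u$. There are three cases.
\begin{enumerate}
\item If $n\mid d$, then $L_0=d\Z\times n\Z$.
\item If $d=1$ and the pairs are not matched, then $p_i-p_j$ is a unit multiple of a side of the triangle $p_kp_lp_m$ other than $p_kp_l$. Hence $L_0=n\Z\times n\Z$.
\item If $d=1$ and the pairs are matched, then $L_0=\{y\equiv q'x\bmod n\}$ by (\ref{matched}). We call these nodes \emph{singular}.
\end{enumerate}

The copies of the triangles $A_i\cap A_j$ fit together into disjoint closed surfaces, oriented by means of $\eta$. The same holds for the triangles $B_k\cap B_l$, using $\epsilon$. Thus $Y$ is a cone-manifold.

\begin{proposition}\label{exists}
The resolution $X$ of $Y$ admits a negative definite connection.
\end{proposition}

\begin{proof}
We check the hypotheses of Theorem \ref{resolution}. Each proper transform has weight at least $n\beta_0>1$.

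At a singular node, write $\{q',q''\}=\{q,q+1\}$, so that $q'q''=n+1$. The rays of the resolution are $\beta_0$ times
\[
(0,n),\quad(1,q'),\quad(q'',1),\quad(n,0).
\]
Indeed, consecutive vectors are bases of $L_0$, and
\[
(0,n)+(q'',1)=q''(1,q'),\qquad(1,q')+(n,0)=q'(q'',1).
\]
So the two exceptional spheres have self-intersections $-q$ and $-q-1$, and satisfy (\ref{adjunction}). Their weights are at least $(q+1)\beta_0\geq4\beta_0>1$.

Now let $\Sigma$ be a proper transform. It is tiled by triangles, and $-\chi(\Sigma)$ is half the number of triangles minus the number of nodes. The number of triangles of $\Sigma$ around a node is twice the index in $\Z$ of the appropriate coordinate projection of $L_0$. It is $2$ at a singular node and at least $2n$ at any other. By Lemma \ref{selfint}, a singular node contributes at least $q/n$ to $-\Sigma\cdot\Sigma$, and the other nodes contribute nothing. Sharing the contribution of each node among the corners which meet there gives
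\[
-\chi(\Sigma)-\Sigma\cdot\Sigma=\frac12\sum_{\text{triangles}}\Bigl(1-\sum_{\text{corners}}w\Bigr),
\]
where $w\leq1-q/n$ at a singular corner and $w\leq1/n$ at any other. Each pair of indices is matched with only one other, so a triangle has at most one singular corner. Every bracket is therefore at least $\min(q-2,n-3)/n>0$.
\end{proof}

\section{The topology of the examples}\label{topology}

\subsection{The fundamental group}

\begin{proposition}\label{pi1}
For every admissible graph, $\pi_1(X)\cong\pi_1|\cG|$.
\end{proposition}

\begin{proof}
Since $\pi_1(X)=\pi_1(Y)$, it suffices to match the covering spaces of $Y$ with those of $|\cG|$.

A covering of $Y$ is tiled by copies of $P$. It gives a set $T'$ with involutions $A_i,B_i$ and an equivariant map $T'\to T$. Such a set comes from a covering precisely when the following holds for every ordering of the indices:
\begin{quote}
$(*)$ a word in $A_i,A_j,B_k,B_l$ which fixes a tile of $T$ fixes all its lifts.
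\end{quote}
This is because the open stars of the vertices of $Y$ are contractible and cover $Y$. In particular $A_i$ and $B_j$ commute on $T'$ when $i\neq j$.

Let $V'$ be the vertex set of a covering of $|\cG|$. Then $V'\times_VT$ satisfies $(*)$, with the $B_i$ acting trivially on $V'$. We will show that every $T'$ has this form.

For $u\in V$, let $T'_u$ be the preimage of $\{u\}\times\{1\}\times R$. The elements $b_{kl}=B_kB_l$ act on $T'_u$, covering the translations of $R$ by $p_k-p_l$. They satisfy $b_{kl}b_{lm}=b_{km}$ and, by $(*)$, $b_{kl}^n=1$. The permutation group they generate is generated by $c_k=b_{k0}$, for $k=1,\dots,4$, and it maps onto $R$. Call $u$ \emph{tight} if this map is an isomorphism.

\emph{Step 1. Special vertices are tight.} The relations (\ref{pentagon}) are invariant under cyclic shifts of the indices, so we may suppose that $uA_1=uA_2=uA_3=uA_4$. Then $a_{ij}=A_iA_j$ acts on $T'_u$ for $i,j\neq0$. By (\ref{matched}) and $(*)$,
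\begin{equation}\label{relation}
a_{ij}=b_{kl}^{-\epsilon(u)q'}\quad\text{on }T'_u,
\end{equation}
where $\{k,l\}$ is matched with $\{i,j\}$ and $(i,j,k,l,m)$ is even.

Since $q'$ is a unit modulo $n$, the element $b_{kl}$ is in turn a power of $a_{ij}$. But $a_{ij}$ commutes with $B_k,B_l,B_m$. Hence $b_{kl},b_{lm},b_{mk}$ generate an abelian group. As $\{i,j\}$ varies, $\{k,l,m\}$ runs over all triples containing $0$. So the $c_k$ commute with one another.

Write the group they generate additively. Up to a common sign, (\ref{relation}) gives
\begin{gather*}
a_{12}=-\varphi^{-1}c_3,\qquad a_{23}=\varphi^{-1}(c_1-c_4),\qquad a_{31}=\varphi c_4,\\
a_{34}=\varphi^{-1}c_2,\qquad a_{42}=-\varphi c_1.
\end{gather*}
The identities $a_{12}a_{23}a_{31}=1$ and $a_{23}a_{34}a_{42}=1$ now become
\begin{equation}\label{linear}
c_3=c_1+\varphi c_4,\qquad c_2=c_4+\varphi c_1 .
\end{equation}
The group therefore has order at most $n^2$, and $u$ is tight.

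\emph{Step 2. All vertices are tight.} The group $R$ is presented on the $c_k$ by their $n$th powers, their commutators and the two relations (\ref{linear}). Each of these relators is a word in the $B$'s which omits some letter $B_i$, and so commutes with $A_i$. If $u$ is not special, then $uA_i$ is special, so the relator acts trivially on $T'_{uA_i}$. It therefore acts trivially on $T'_u=T'_{uA_i}A_i$. Hence $u$ is tight.

\emph{Step 3. Conclusion.} Let $V'$ be the set of orbits in $T'$ of the group generated by the $B$'s. By tightness, each orbit maps bijectively to some $\{u\}\times\{\pm1\}\times R$. The differences $p_k-p_l$ with $k,l\neq i$ generate $R$. So the orbits are unchanged if we omit $B_i$, and it follows that $A_i$ permutes them. Thus $V'$ is the vertex set of a covering graph of $\cG$, and $T'=V'\times_VT$ equivariantly.

It remains to see that each bicoloured cycle lifts to closed cycles of the same length $2d$. If $n\mid d$, then $(A_iA_j)^d$ fixes the tiles over the cycle, and by $(*)$ it fixes their lifts. If $d=1$, then $A_iA_j$ acts on those lifts as a word in the $B$'s, as in (\ref{relation}). In either case $(A_iA_j)^d$ fixes the corresponding points of $V'$. So $V'$ defines a covering of $|\cG|$.

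The constructions $V'\mapsto T'$ and $T'\mapsto V'$ are mutually inverse and respect maps of coverings. They therefore identify the deck groups of the two universal covers.
\end{proof}

\subsection{Euler characteristic and signature}

Let $S$ be the number of singular nodes. Each lies in $4n$ tiles, and a tile has at most ten singular vertices. Hence
\begin{equation}\label{S}
S\leq\frac{5|T|}{2n}.
\end{equation}

\begin{lemma}\label{numbers}
The resolution satisfies
\[
\chi(X)\geq\Bigl(1-\frac5n\Bigr)|T|,\qquad3\tau(X)=-(2q+1)\Bigl(1+\frac1n\Bigr)S .
\]
\end{lemma}

\begin{proof}
The space $Y$ has $|T|$ four-cells, $5|T|$ three-cells and $5|T|$ hexagons. Suppose it has $\Delta$ triangles, and so $3\Delta/2$ edges. Resolving a singular node raises the Euler characteristic by $2$, so
\begin{equation}\label{euler}
\chi(X)=|T|-\tfrac12\Delta+\#\{\text{nodes}\}+2S.
\end{equation}
Each triangle lies in at least $2n$ tiles, so $\Delta\leq10|T|/n$. This proves the inequality.

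For the signature, regard $Y$ as an orbifold with $S$ singular points, each the quotient of $\C^2$ by $\Z/n$ acting with weights $(1,q)$. Round off the two-dimensional cones in the product metric on $N$, keeping their rotational symmetry. Patch the result to the hyperbolic metric with a rotation-invariant cut-off. This gives a smooth orbifold metric on $Y$. Every point of $Y\setminus D$ is fixed by an orientation-reversing local isometry of this metric, so its Pontrjagin form vanishes. The orbifold signature theorem \cite{kawasaki} then leaves only the contributions of the singular points:
\[
\tau(Y)=-\frac Sn\sum_{j=1}^{n-1}\cot\frac{\pi j}{n}\cot\frac{\pi jq}{n}=-4S\,\mathfrak s(q,n),
\]
where $\mathfrak s$ is the Dedekind sum. The reciprocity law \cite{HZ} states that
\[
12\,\mathfrak s(q,n)+12\,\mathfrak s(n,q)=\frac{q^2+n^2+1}{qn}-3 .
\]
As $n\equiv-1\bmod q$, we have $12\,\mathfrak s(n,q)=-(q-1)(q-2)/q$. Hence $12\,\mathfrak s(q,n)=(2q+1)(1+1/n)-6$. Finally, $\tau(X)=\tau(Y)-2S$.
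\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
For each $q\geq3$, take the graph given by Lemma \ref{graphs}. By Propositions \ref{exists} and \ref{pi1}, the manifold $X$ has a negative definite connection and fundamental group $\Gamma$. The graph has bicoloured cycles of length $2$, so $S>0$. Thus $X$ contains a sphere of self-intersection $-q$, and $\pi_2(X)\neq0$.

By (\ref{S}) and Lemma \ref{numbers}, both $\chi(X)$ and $\chi(X)+3\tau(X)$ are at least $(1-O(1/q))|T|$, with an absolute implied constant. Since $|T|\geq4n^2$, both tend to infinity with $q$.
\end{proof}

\begin{remark}
The smallest example has $q=3$ and $n=11$, with $\cG$ consisting of two vertices joined by five edges. There are $484$ tiles, $440$ triangles and $130$ nodes, of which $110$ are singular. The manifold $X$ is simply connected, and (\ref{euler}) and Lemma \ref{numbers} give $\chi=614$ and $\tau=-280$.
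\end{remark}

\section{Concluding remarks}

Our connections come from a Riemannian metric outside a neighbourhood of $C$, but we have not shown that they can be chosen to do so everywhere. It remains open whether a closed simply connected four-manifold can satisfy the negative case of the Riemannian curvature inequalities of \cite[\S\S3--4]{FP09}. The results on minimal surfaces in that article depend on those inequalities, so we do not claim them for the manifolds constructed here.

The method also says nothing about \emph{positive} definite connections. There the expectation is that only $S^4$ and $\overline{\C\mathbb P}^2$ occur, which is known in the presence of a circle symmetry \cite{FP15}.

Finally, Theorem \ref{main} shows that no obstruction to negative definite connections can depend on the fundamental group alone. The only general obstruction we know is still $2\chi+3\tau>0$ (see \cite[\S2.3]{FP09}). It would be interesting to find how small a simply connected example can be.

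\end{document}
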